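# Some semi-continuity theorems for functions subharmonic on complex lines

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that a function on an open subset of $\mathbb C^n$ which is subharmonic on every complex line is upper semi-continuous, and hence plurisubharmonic. No growth or measurability condition is needed. This answers a question going back to Lelong. It is enough to use the lines whose directions form a Borel set of Hausdorff dimension greater than $2n-3$, and this threshold is sharp. We also show that a function which is subharmonic in one variable and harmonic in the other need not be subharmonic.

## 1. Introduction and summary of results

We consider the question of whether upper semi-continuity can be omitted from the definition of a plurisubharmonic function. Throughout, $n\ge2$, $\Omega$ is an open subset of $\mathbb C^n$, $\langle\cdot,\cdot\rangle$ is the Hermitian inner product, and $B(p,r)$ is an open ball. The space of complex directions is $\mathbb P=\mathbb P^{n-1}(\mathbb C)$. We represent its points by unit vectors, with distance $\min_\theta|v-e^{i\theta}v'|$. A subharmonic function of one complex variable is, as usual, upper semi-continuous with values in $[-\infty,\infty)$. We allow it to be identically $-\infty$ on a component.

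For $V\subset\mathbb P$, call $u:\Omega\to[-\infty,\infty)$ *$V$-subharmonic* if
$$\zeta\mapsto u(a+\zeta v)$$
is subharmonic on $\{\zeta:a+\zeta v\in\Omega\}$ for every $a\in\mathbb C^n$ and every $v\in V$. When $V$ consists of the coordinate directions, $u$ is *separately subharmonic*. A function is *plurisubharmonic* if it is $\mathbb P$-subharmonic and upper semi-continuous on $\Omega$.

In Lelong's paper of 1945 [L1], a local upper bound is assumed and semi-continuity is deduced from it. Avanissian [Av] showed that the coordinate directions suffice for this deduction.

**Theorem 1.1** (Lelong, Avanissian). *A separately subharmonic function which is locally bounded above is upper semi-continuous.*

The upper bound has since been weakened several times. Arsove [Ar] replaced it by a locally integrable majorant, and Riihentaus [R] by a majorant in $L^p_{\rm loc}$ for some $p>0$. Armitage and Gardiner [AG] showed that local integrability of a sufficiently high power of $\log^+u^+$ is enough. Some condition is necessary, since Wiegerinck [W] constructed a separately subharmonic function which is not locally bounded above. His example leaves open the original question, in which all complex lines are available.

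A second question, studied since [Ar], concerns functions that are subharmonic in one variable and harmonic in the other; see [WZ] and [S]. Separately harmonic functions are harmonic [L2]. Imomkulov [I] and Cegrell and Sadullaev [CS] obtained positive results when the subharmonic sections are real analytic. That hypothesis was relaxed in [KT].

**Theorem 1.2** (Kołodziej and Thorbiörnson). *Suppose that $u(z,w)$ is subharmonic and of class $C^2$ in $z$ for each $w$, and harmonic in $w$ for each $z$. Then $u$ is subharmonic.*

To our knowledge, neither question has been answered without an added growth or regularity hypothesis. Our main result is the following.

**Theorem 1.3.** *Let $V\subset\mathbb P$ be a Borel set of Hausdorff dimension greater than $2n-3$. Then every $V$-subharmonic function on $\Omega$ is upper semi-continuous.*

Since $\mathbb P$ has dimension $2n-2$, this settles the first question.

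**Theorem 1.4.** *A function $u:\Omega\to[-\infty,\infty)$ which is subharmonic on every complex line is plurisubharmonic.*

The dimension in Theorem 1.3 cannot be lowered.

**Theorem 1.5.** *The set*
$$V_0=\{v\in\mathbb P:\ v_2\ne0,\ v_1/v_2\in[-1,1]\}$$
*has dimension $2n-3$ and spans $\mathbb C^n$. There is a finite $V_0$-subharmonic function on the unit ball which is unbounded above in every neighborhood of the origin.*

The second question has a negative answer. In particular, the class $C^2$ in Theorem 1.2 cannot be replaced by the class of continuous functions. Let $\Sigma=\{x+iy:|y|<1\}$ and let $\mathbb D$ be the unit disc.

**Theorem 1.6.** *There is a function $u:\Sigma\times\mathbb D\to\mathbb R$ such that*

1. *$u(\cdot,w)$ is continuous and subharmonic for every $w$,*
2. *$u(z,\cdot)$ is harmonic for every $z$, and*
3. *$u$ is unbounded above on a compact subset of $\Sigma\times\mathbb D$.*

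*Thus $u$ is not subharmonic.*

Adding idle variables gives such examples on domains in $\mathbb R^l\times\mathbb R^m$ for all $l,m\geq2$.

The proof of Theorem 1.3 resembles an argument in the uniqueness theory of multiple trigonometric series. Ash and Wang [AW, §§3–5], building on Bourgain [B], prove that a function known only through pointwise conditions is upper semi-continuous. They show that the exceptional set can be neither thin nor thick. A maximum principle excludes the first possibility. The second is excluded by an $L^2$ estimate and a covering count, which together control the probability that a Brownian path hits a set.

Our proof differs in three ways. Random complex lines replace Brownian paths. Continuity of measure replaces Baire's theorem as the means of making pointwise bounds uniform. Finally, the maximum principle and the $L^2$ estimate are applied alternately, which gives the sharp dimension. The $L^2$ estimate that we need belongs to the projection theory of Marstrand [Ma], Kaufman [Ka] and Falconer [F].

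Sections 2 through 5 contain the proof of Theorem 1.3. The two examples are constructed in Sections 6 and 7.

## 2. Proof of Theorem 1.3

We need measurability before any upper bound is known. The next lemma supplies it and includes Theorem 1.1. The use of iterated averages is classical in this subject; compare [Av], [Ar], and the measurability theorem of Davies [D].

**Lemma 2.1.** *A separately subharmonic function $u$ is Borel measurable. If it is locally bounded above, it is upper semi-continuous.*

*Proof.* We work on a polydisc with closure in $\Omega$ and use only small radii. Fix $N>0$ and put
$$f=\min\{\max\{u,-N\},N\}.$$
Let $A^j_r$ denote the average over a disc of radius $r$ in the $j$th variable.

If $\phi$ is a finite subharmonic function in the plane, then $\limsup_{\zeta\to a}\phi(\zeta)\le\phi(a)$, while its disc averages about $a$ are at least $\phi(a)$. Hence the disc averages of $|\phi-\phi(a)|$ tend to zero. Applying this to the sections of $\max\{u,-N\}$ gives
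$$\lim_{r\to0}A^j_rf(z)=f(z)\qquad\text{for every }z\text{ and }j.\tag{2.1}$$

Suppose that $|g|\le N$ and that $g$ is upper semi-continuous in each variable separately. Then $A_r^jg$ is defined, and it is Lipschitz in the $j$th variable with constant $CN/r$. By Fatou's lemma it is upper semi-continuous in each other variable. It also inherits any uniform Lipschitz bound that $g$ has in another variable. Consequently
$$F_{r_1,\dots,r_n}=A^n_{r_n}\cdots A^1_{r_1}f$$
is well defined and continuous.

Let $r_1\to0$ along a sequence. By (2.1) and bounded convergence, applied to one integral at a time, $F_{r_1,\dots,r_n}$ tends pointwise to $A^n_{r_n}\cdots A^2_{r_2}f$. Next let $r_2\to0$, and so on. After $n$ limits we reach $f$, which is therefore Borel. No order of integration has been changed. Letting $N\to\infty$ shows that $u$ is Borel.

If $u\le N$ near the closed polydisc, then $f=\max\{u,-N\}$ is separately subharmonic there, so $F_{r_1,\dots,r_n}\ge f$. Thus $f$ is the infimum of these continuous functions. Hence $f$ is upper semi-continuous, and so is $u=\inf_N\max\{u,-N\}$. ∎

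Frostman's lemma [M1, Theorem 8.8] states that a Borel set of dimension greater than $\alpha$ contains a compact set carrying a probability measure which gives mass $O(r^\alpha)$ to balls of radius $r$. Applying it in a coordinate chart, we find $\kappa\in(0,1)$ and a probability measure $\gamma$ on a compact subset of $V$ such that
$$\gamma(B(v,r))\le Cr^{2n-2-\kappa}\qquad(v\in\mathbb P,\ r>0).\tag{2.2}$$

The following key lemma is proved in Section 3.

**Lemma 2.2.** *Suppose that a compact subset of $V$ carries a probability measure $\gamma$ satisfying (2.2), with $0<\kappa<1$. Then every Borel $V$-subharmonic function is locally bounded above.*

We can now prove Theorem 1.3. A projective hyperplane has dimension $2n-4$, so $V$ contains $n$ linearly independent directions. In the corresponding linear coordinates $u$ is separately subharmonic. It is Borel by Lemma 2.1, and so locally bounded above by Lemma 2.2. The second part of Lemma 2.1 now shows that it is upper semi-continuous. ∎

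## 3. Proof of Lemma 2.2

We first describe the argument. If $u$ is unbounded above near a point, then all the sets $\{u\ge k\}$ come close to that point. The maximum principle prevents these sets from being thin: a measure on one of them can be spread along parallel lines without leaving the set. If the direction is well chosen, this gains one dimension at a cost of only $\kappa$. After finitely many steps we have a measure of dimension greater than $2n-2+\kappa$. But a set carrying such a measure meets a definite proportion of the lines with directions in $V$. This is impossible for all $k$, because $u$ is locally bounded above on each line.

We fix some notation. For a compactly supported probability measure $\mu$ on a Euclidean space of real dimension $d$, let
$$I_s(\mu)=\iint|z-z'|^{-s}\,d\mu(z)\,d\mu(z').$$
We use the standard identity [M2, Theorem 3.10]
$$I_s(\mu)=c_{d,s}\int|\hat\mu(\xi)|^2|\xi|^{s-d}\,d\xi\qquad(0<s<d),\tag{3.1}$$
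where both sides may be infinite. On $\mathbb C^n$ we take $\hat\mu(\xi)=\int e^{-i\Re\langle z,\xi\rangle}d\mu(z)$.

Let $\pi_v$ be the orthogonal projection onto the Hermitian complement $v^\perp$, which has real dimension $2n-2$. Write $\pi_v\mu$ for the image of $\mu$. Its Fourier transform is the restriction of $\hat\mu$ to $v^\perp$. Put
$$J_t(\mu,v)=\int_{v^\perp}|\hat\mu(\xi)|^2|\xi|^{t-2n+2}\,d\xi\qquad(0<t\le2n-2).$$
By Fatou's lemma this is a lower semi-continuous function of $v$. For $t<2n-2$ it is a constant multiple of $I_t(\pi_v\mu)$. For $t=2n-2$ it is a constant multiple of $\|\pi_v\mu\|_2^2$, interpreted as $\infty$ when $\pi_v\mu$ has no $L^2$ density.

Two lemmas are needed. The first is Falconer's projection estimate [F], adapted to complex directions. We prove it in Section 4.

**Lemma 3.1.** *Let $\gamma$ satisfy (2.2) and let $0<t\le2n-2$. For every probability measure $\mu$ carried by a closed ball of radius $1$ in $\mathbb C^n$,*
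$$\int J_t(\mu,v)\,d\gamma(v)\le C\,I_{t+\kappa}(\mu),$$
*where $C$ depends only on $n$, $t$, $\kappa$ and $\gamma$.*

The second is the only place where the maximum principle enters. We prove it in Section 5.

**Lemma 3.2.** *Let $u$ be Borel and $V$-subharmonic, let $v\in V$, and let $X=\{u\ge M\}$, where $M$ is real. Suppose that $\overline B(p,2\rho)\subset\Omega$ and that $\mu$ is a probability measure carried by $X\cap\overline B(p,\rho)$. Then there is a probability measure $\mu'$ carried by $X\cap\overline B(p,2\rho)$ such that*
$$I_s(\mu')\le C_s\rho^{-s}\qquad(0<s<1),\tag{3.2}$$
$$I_{t+1}(\mu')\le C_t\rho^{-1}I_t(\pi_v\mu)\qquad(t>0).\tag{3.3}$$

We return to Lemma 2.2. Fix $q\in\Omega$ and $0<\ell\le1$ with $K=\overline B(q,2\ell)\subset\Omega$. Suppose that $u$ is unbounded above on $B(q,\ell)$. For each positive integer $k$, put
$$Y_k=\{z\in K:u(z)\ge k\}$$
and choose $p_k\in Y_k\cap B(q,\ell)$. In the rest of this section, all constants are independent of $k$.

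*Step one: the sets $Y_k$ are not thin.* Since $\kappa<1$, we may choose exponents
$$\kappa<s_0<s_1<\dots<s_m=2n-2+\kappa,\qquad s_0<1,\qquad s_{j+1}-s_j\le1-\kappa.$$
Set $\ell_j=2^{j-m}\ell$. We construct probability measures $\mu_{k,j}$ on $Y_k\cap\overline B(p_k,\ell_j)$ with
$$I_{s_j}(\mu_{k,j})\le C\qquad(0\le j\le m).\tag{3.4}$$

For $j=0$, apply Lemma 3.2 to the unit mass at $p_k$, with $M=k$, $\rho=\ell_0/2$ and any $v\in V$. Then (3.2) gives (3.4).

Suppose that $\mu_{k,j}$ has been constructed and that $j<m$. The number $t=s_j-\kappa$ lies in $(0,2n-2)$. By Lemma 3.1 and (3.4), there is $v\in V$ with
$$I_t(\pi_v\mu_{k,j})\le C.$$
Apply Lemma 3.2 in this direction, with $\rho=\ell_j$, and call the resulting measure $\mu_{k,j+1}$. By (3.3), its energy of order $s_j+1-\kappa$ is bounded. Its support has diameter at most $2$ and $s_{j+1}\le s_j+1-\kappa$, so (3.4) holds for $j+1$.

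Write $\mu_k=\mu_{k,m}$. One more application of Lemma 3.1, with $t=2n-2$, gives
$$\int\|\pi_v\mu_k\|_2^2\,d\gamma(v)\le C\qquad\text{for all }k.\tag{3.5}$$

*Step two: the sets $Y_k$ are not thick.* Fix $v\in V$. The sets $\pi_vY_k$ are bounded and decrease with $k$. They are projections of Borel sets, hence analytic. By Lusin's theorem, analytic sets are measurable for the completion of every $\sigma$-finite Borel measure [Ke, Theorem 21.10]. In particular, they are Lebesgue measurable.

Their intersection is empty. Indeed, a point $a$ belonging to all of them would give a line $a+\mathbb Cv$ such that $u$ is unbounded above on its intersection with $K$. This intersection is compact, and $u$ is upper semi-continuous on the line, so that cannot happen.

It follows that the Lebesgue measure $|\pi_vY_k|$ in $v^\perp$ tends to zero. Since $\pi_v\mu_k$ is a probability measure carried by $\pi_vY_k$, the Cauchy–Schwarz inequality gives
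$$\|\pi_v\mu_k\|_2^2\ge|\pi_vY_k|^{-1}\longrightarrow\infty.$$
This holds for every $v\in V$. By Fatou's lemma it contradicts (3.5). Hence $u$ is bounded above on $B(q,\ell)$. ∎

## 4. Proof of Lemma 3.1

We begin with a covering count. Let $e$ be a unit vector and let $0<\delta<1$. The set $\{v:|\langle e,v\rangle|\le\delta\}$ lies within distance $C\delta$ of a projective hyperplane. That hyperplane is a compact manifold of real dimension $2n-4$, so the set is covered by $C\delta^{4-2n}$ balls of radius $\delta$. By (2.2),
$$\gamma\{v:|\langle e,v\rangle|\le\delta\}\le C\delta^{2-\kappa}.$$
The same bound is trivial for $\delta\ge1$. A dyadic decomposition now gives, for $|\eta|\ge1$,
$$\int(1+|\langle\eta,v\rangle|)^{-3}\,d\gamma(v)\le C\sum_{j\ge0}2^{-3j}\Big(\frac{2^j}{|\eta|}\Big)^{2-\kappa}\le C(1+|\eta|)^{\kappa-2}.\tag{4.1}$$
The resulting inequality also holds for $|\eta|<1$.

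After a translation, $\mu$ is carried by the closed unit ball. Choose $\varphi\in C_c^\infty(\mathbb C^n)$ equal to $1$ on that ball. Then $\hat\mu$ is a constant multiple of $\hat\varphi*\hat\mu$, and the Cauchy–Schwarz inequality gives
$$|\hat\mu(\xi)|^2\le C\int|\hat\varphi(\xi-\eta)|\,|\hat\mu(\eta)|^2\,d\eta.\tag{4.2}$$

Put $a=2n-2-t\ge0$. Since $t>0$ and $|\hat\mu|\le1$, the region $|\xi|\le1$ contributes at most $C$ to $J_t(\mu,v)$. For $|\xi|\ge1$ we have
$$|\xi|^{-a}\le C(1+|\eta|)^{-a}(1+|\xi-\eta|)^a.$$
The distance from $\eta$ to $v^\perp$ is $|\langle\eta,v\rangle|$, and $\hat\varphi$ decreases rapidly. Therefore
$$\int_{v^\perp}|\hat\varphi(\xi-\eta)|(1+|\xi-\eta|)^a\,d\xi\le C(1+|\langle\eta,v\rangle|)^{-3}.$$
Inserting these estimates and (4.2) into the definition of $J_t$, we obtain
$$J_t(\mu,v)\le C+C\int|\hat\mu(\eta)|^2(1+|\eta|)^{-a}(1+|\langle\eta,v\rangle|)^{-3}\,d\eta.$$

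Integrate in $v$ and use (4.1). Since $0<t+\kappa<2n$, the identity (3.1) yields
$$\int J_t(\mu,v)\,d\gamma(v)\le C+C\int|\hat\mu(\eta)|^2(1+|\eta|)^{t+\kappa-2n}\,d\eta\le C+CI_{t+\kappa}(\mu).$$
The additive constant can be absorbed, because $I_{t+\kappa}(\mu)\ge2^{-t-\kappa}$. ∎

## 5. Proof of Lemma 3.2

Let $z\in X\cap\overline B(p,\rho)$ and $0\le r\le\rho$. The function $\zeta\mapsto u(z+\zeta v)$ is subharmonic near the closed disc $|\zeta|\le r$. It attains a maximum on the circle $|\zeta|=r$, and this maximum is at least $u(z)\ge M$. Thus
$$\Theta(z,r)=\{\theta\in[0,2\pi]:z+re^{i\theta}v\in X\}$$
is nonempty. It is compact, by upper semi-continuity on the line. Let $\theta(z,r)$ be its least element, and put
$$F(z,r)=z+re^{i\theta(z,r)}v\in X\cap\overline B(p,2\rho).$$

For each $b$, the set $\{(z,r):\theta(z,r)\le b\}$ is the projection of the Borel set
$$\{(z,r,\theta):\theta\in\Theta(z,r),\ \theta\le b\}.$$
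It is therefore analytic. So $F$ is measurable for the completion of the probability measure $d\mu(z)\,dr/\rho$. Let $\mu'$ be the image of that measure under $F$.

Fix $z,r,z'$, and write
$$x=F(z,r),\qquad h=|\pi_v(z-z')|,\qquad b=|\langle x-z',v\rangle|.$$
For $x'=F(z',r')$ we have $|\pi_v(x-x')|=h$ and
$$|\langle x-x',v\rangle|=\big|\langle x-z',v\rangle-r'e^{i\theta(z',r')}\big|\ge|b-r'|.$$
Hence
$$|x-x'|^2\ge h^2+(b-r')^2,$$
where neither $h$ nor $b$ depends on $r'$. For $0<s<1$ this gives
$$\frac1\rho\int_0^\rho|x-x'|^{-s}\,dr'\le\frac1\rho\int_0^\rho|b-r'|^{-s}\,dr'\le C_s\rho^{-s}.$$
For $t>0$ it gives
$$\frac1\rho\int_0^\rho|x-x'|^{-t-1}\,dr'\le\frac1\rho\int_{\mathbb R}(h^2+y^2)^{-(t+1)/2}\,dy=C_t\rho^{-1}|\pi_v(z-z')|^{-t}.$$
Integration in $z$, $r$ and $z'$ proves (3.2) and (3.3). This completes the proof of Theorem 1.3. ∎

## 6. Proof of Theorem 1.5

As in Wiegerinck's example [W], we add functions whose supports are so placed that each admissible line meets at most one of them.

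In the chart $v_2=1$, the set $V_0$ is $[-1,1]\times\mathbb C^{n-2}$. It therefore has dimension $2n-3$ and spans $\mathbb C^n$. Write $z_j=x_j+iy_j$. For $k\ge1$ put
$$c_k=2^{-k},\qquad\varepsilon_k=c_k/100,\qquad N_k=4\varepsilon_k^{-4},$$
and define on the unit ball
$$\psi_k=\varepsilon_k^2(2+x_2)-(y_1-c_k)^2-y_2^2,\qquad u_k=\max\{e^{N_k\psi_k}-1,\,0\}.$$

Parametrize a line with direction in $V_0$ as $a+\zeta(\lambda,1,\dots)$, where $-1\le\lambda\le1$ and $\zeta=\xi+i\eta$. On this line,
$$\partial_\xi\psi_k=\varepsilon_k^2,\qquad\Delta_\zeta\psi_k=-2(1+\lambda^2)\ge-4.$$
Thus
$$\Delta_\zeta e^{N_k\psi_k}=N_ke^{N_k\psi_k}\big(N_k|\nabla_\zeta\psi_k|^2+\Delta_\zeta\psi_k\big)\ge0,$$
and $u_k$ is $V_0$-subharmonic.

The quantity $y_1-\lambda y_2$ has a constant value $c$ on the line. Where $u_k>0$, we have $|y_1-c_k|<2\varepsilon_k$ and $|y_2|<2\varepsilon_k$. So the line can meet $\{u_k>0\}$ only if $|c-c_k|<4\varepsilon_k$, and this holds for at most one $k$. Consequently $u=\sum_ku_k$ is finite and $V_0$-subharmonic. Finally,
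$$u(ic_k,0,\dots,0)=e^{8/\varepsilon_k^2}-1\longrightarrow\infty.\qquad∎$$

## 7. Proof of Theorem 1.6

The function will have the form
$$u(z,w)=\sum_{k\ge1}a_k(z)h_k(w),$$
with $a_k$ subharmonic and $h_k$ harmonic. A term fails to be subharmonic in $z$ when $h_k(w)<0$, and the next term will repair it. Each $a_k$ will be large only on thin strips, and the strips belonging to different terms will be disjoint.

For a finite set $E\subset\mathbb R$, let $\lambda_E$ be length measure on the segments $\{x+iy\in\Sigma:x\in E\}$. For an interval $I=(\alpha,\alpha+\sigma)$ with $0<\sigma\le1$, define
$$\beta_I(x+iy)=e^{\pi(y+1)/\sigma}\sin\frac{\pi(x-\alpha)}{\sigma}\quad\text{for }x\in I,$$
and let $\beta_I=0$ elsewhere on $\Sigma$. This function is continuous and satisfies $0\le\beta_I\le e^{2\pi/\sigma}$. It is at least $1$ at the midpoint of $I$. Its distributional Laplacian lies on the two segments through the endpoints of $I$, where it has the bounded density
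$$(\pi/\sigma)e^{\pi(y+1)/\sigma}\ge\pi.$$

Now let $p\in\mathbb R$ and $0<\delta\le\sigma$, and take $I=(p+\delta,p+\delta+\sigma)$. Let $\tau(x)$ be the tent function with support $[p,p+\delta+\sigma]$ and peak value $\delta$ at $p+\delta$. Its slope jumps by $1$, $-(1+\delta/\sigma)$ and $\delta/\sigma$ at its three corners. Since $1+\delta/\sigma<\pi$, the function $b=\tau+\beta_I$ satisfies
$$\Delta b\ge\lambda_{\{p\}},\qquad0\le b\le1+e^{2\pi/\sigma},\qquad b\le\delta\ \text{ for }x\notin I.\tag{7.1}$$
Its Laplacian lies on the three segments through the corners and has bounded density there. We call $b$ the *right block* at $p$ and $I$ its *interval*. The *left block* is its reflection in the line $x=p$. Note that the bound $1+e^{2\pi/\sigma}$ does not depend on $\delta$.

We construct inductively the following objects:

- a continuous function $a_k$ on $\Sigma$, and the real part $h_k$ of a polynomial $g_k$;
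- a finite set $E_k\subset\mathbb R$, and a nonempty finite family $\mathcal I_k$ of open intervals;
- numbers $\Lambda_k>0$, $\varepsilon_k\in(0,1]$ and $w_k\in(0,\frac12]$.

With $H_k=\max_{\overline{\mathbb D}}|h_k|$, they will have these properties.

(a) The intervals in $\mathcal I_1,\dots,\mathcal I_k$ have pairwise disjoint closures, and none of these open intervals contains a point of $E_k$.

(b) $0\le\Delta a_k\le\Lambda_k\lambda_{E_k}$.

(c) $0\le\varepsilon_ka_k\le2^{-k}$ on $\Sigma$. Also $H_ka_k(x+iy)\le2^{-k}$ if $x$ belongs to no interval of $\mathcal I_k$, and $a_k\ge1$ at the midpoint of each interval of $\mathcal I_k$.

(d) $h_k(0)\ge\varepsilon_k/2$ and $h_k(w_k)\le0$.

To start, take
$$\mathcal I_1=\{(0,1)\},\quad a_1=\beta_{(0,1)},\quad E_1=\{0,1\},\quad g_1(w)=1-2w,$$
with $w_1=\frac12$, $\varepsilon_1=\frac12e^{-2\pi}$ and $\Lambda_1=\pi e^{2\pi}$. Suppose that stage $k$ is complete. We make three choices, and their order matters.

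*First choice: the width.* By (a), each $p\in E_k$ has a side on which a short adjoining open interval misses the closures of all the intervals constructed so far. Choose such a side for each $p$. Take $0<\sigma\le2^{-k}$ so small that the adjoining open intervals $T_p$ of length $3\sigma$ are pairwise disjoint and miss both $E_k$ and those closures. Set
$$\varepsilon_{k+1}=2^{-k-1}\big(1+e^{2\pi/\sigma}\big)^{-1}.$$

*Second choice: the harmonic factor.* By (d), there is $w_{k+1}\in(0,w_k)$ with $h_k(w_{k+1})=\varepsilon_k/8$. Let $R>1+\max_{\overline{\mathbb D}}|g_k|$. The three compact sets
$$\{|\omega|\le R,\ \Re\omega\le0\},\qquad\{|\omega|\le R,\ \Re\omega\ge\varepsilon_k/4\},\qquad\{g_k(w_{k+1})\}$$
are disjoint, and their union has connected complement. By Runge's theorem, a polynomial $P$ can be made uniformly close to any three prescribed constants on them. Put $g_{k+1}=P\circ g_k$. We can thus arrange that $h_{k+1}(w_{k+1})\le0$ and that, on $\overline{\mathbb D}$,
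$$h_{k+1}\ge\Lambda_kH_k+k\qquad\text{where }h_k\le0,\tag{7.2}$$
$$\varepsilon_{k+1}/2\le h_{k+1}\le\varepsilon_{k+1}\qquad\text{where }h_k\ge\varepsilon_k/4.\tag{7.3}$$
In particular, (d) holds at stage $k+1$.

*Third choice: the gap.* Put $\delta=\min\{\sigma,\,2^{-k-1}/H_{k+1}\}$. Let $a_{k+1}$ be the sum, over $p\in E_k$, of the blocks at $p$ on the chosen sides, with parameters $\sigma$ and $\delta$. Let $\mathcal I_{k+1}$ consist of their intervals. Form $E_{k+1}$ by adding the endpoints of these intervals to $E_k$.

The block at $p$ vanishes for $x\notin T_p$, and the closure of its interval lies in $T_p$. Hence (a), (b) and (c) follow from (7.1), for a suitable $\Lambda_{k+1}$. We also have
$$\Delta a_{k+1}\ge\lambda_{E_k}.\tag{7.4}$$
This completes the induction. Since $\sigma\le2^{-k}$ at the $k$th step, all the intervals lie in $[-2,3]$.

It remains to check the three assertions of the theorem.

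Fix $z=x+iy$. By (a), there is at most one $k$ for which $x$ lies in an interval of $\mathcal I_k$. For every other $k$, (c) gives $a_k(z)H_k\le2^{-k}$. The series therefore converges uniformly in $w$, and $u(z,\cdot)$ is harmonic.

Next fix $w$. We claim that
$$0<h_k(w)\le\varepsilon_k\qquad\text{for all large }k.\tag{7.5}$$
If $h_k(w)\ge\varepsilon_k/4$ for some $k$, this follows by repeated use of (7.3). Otherwise $h_k(w)<\varepsilon_k/4$ for every $k$. In that case $h_k(w)>0$ for every $k$, since $h_k(w)\le0$ would give $h_{k+1}(w)\ge1$ by (7.2). This proves the claim.

By (7.5) and (c), the series converges uniformly in $z$. If $h_k(w)<0$, then $h_{k+1}(w)>0$, and (b), (7.2) and (7.4) give
$$\Delta\big(h_k(w)a_k+h_{k+1}(w)a_{k+1}\big)\ge\big(h_{k+1}(w)-\Lambda_kH_k\big)\lambda_{E_k}\ge0.$$
Pair each term having a negative coefficient with its successor. These pairs are disjoint, and all the unpaired terms are subharmonic. By (7.5), every sufficiently long partial sum is therefore subharmonic. Hence $u(\cdot,w)$ is continuous and subharmonic.

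Finally, let $z_k$ be the midpoint of an interval of $\mathcal I_{k+1}$. By (a), (c), (d) and (7.2),
$$u(z_k,w_k)\ge a_{k+1}(z_k)h_{k+1}(w_k)-\sum_{j\ne k+1}2^{-j}\ge k-1.$$
The points $(z_k,w_k)$ all lie in the compact subset $[-2,3]\times[0,\frac12]$ of $\Sigma\times\mathbb D$. ∎
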